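# Uniqueness of blow-ups and sharp convergence rates at the two-phase singular points of the vectorial Bernoulli problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the vectorial Alt–Caffarelli functional have a unique blow-up at every two-phase singular point, in all dimensions. The rank-$j$ stratum lies locally in a $C^1$ manifold of codimension $j$, with an explicit modulus of continuity. The rescalings converge at rate $r^c$ if $j=1$, $e^{-c\sqrt{|\log r|}}$ if $j=2$, and $|\log r|^{-2/(j-2)}$ if $j\ge3$. Examples show that the last two rates are sharp. The same sharp rates follow for the classical obstacle problem.

## 1. Introduction

Let $D\subset\mathbb R^d$ be open, $d\ge2$, and let $U:D\to\mathbb R^k$ be a local minimizer of
$$J(U)=\int|\nabla U|^2+\Lambda\,|\{U\ne0\}|,$$
where $\Lambda>0$ is constant. Dividing $U$ by $\sqrt\Lambda$, we take $\Lambda=1$. Put $\Omega_U=\{U\neq0\}$ and $U_{x,r}(y)=U(x+ry)/r$.

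The two-phase singular set $\Sigma=\mathrm{Sing}_2(\partial\Omega_U)$ consists of the points of $\partial\Omega_U\cap D$ where $\Omega_U$ has density one. Every blow-up at $x\in\Sigma$ is linear, and its rank depends only on $x$ [MTV2]. Let $S_j\subset\Sigma$ be the set where this rank is $j$. We identify matrices with linear maps.

### Previous results

De Philippis, Engelstein, Spolaor and Velichkov [DESV] showed that $S_j$ is $(d-j)$-rectifiable with locally finite measure, and that the blow-up is unique at $\mathcal H^{d-1}$-almost every point of $\Sigma$. The uniqueness statement gives no information on $S_j$ for $j\ge2$.

Allen, Kriventsov and Neumayer [AKN] proved rectifiability and almost everywhere uniqueness for general pairs of functions with positive Alt–Caffarelli–Friedman limit. In that generality, uniqueness at every point is false [AK].

Uniqueness everywhere, with $C^{1,\alpha}$ structure, is known for $d=2$ [SpV] and for $k=1$ [DSV]. The survey [TV] lists the structure of the singular set for $d>2$ as an open problem.

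Most recently, Siclari and Velichkov [SV1, SV2] classified the linear minimizers: they are the matrices whose singular values have sum at least $1$. They also showed that this sum does not depend on the blow-up sequence.

### New results

**Theorem 1.** At every $x\in\Sigma$ the blow-up is unique; call it $A_x$. Let $\omega(r)=|\log r|^{-1/(2d+3)}$. For every compact $F\subset D$ there are $C,r_0>0$ such that
$$\|U_{x,r}-A_x\|_{L^2(\partial B_1)}\le C\omega(r),\qquad |A_x-A_y|\le C\omega(|x-y|)\tag{1.1}$$
whenever $x,y\in\Sigma\cap F$ and $r,|x-y|<r_0$. In particular, $U$ is differentiable at every point of $\Sigma$. Near each point of $S_j$, the whole set $\Sigma$ lies in a single $C^1$ submanifold of dimension $d-j$.

It follows that a point of $S_d$ is an isolated zero of $U$, so $U$ is harmonic near it. For the other strata we have the following.

**Theorem 2.** Let $1\le j\le d-1$ and $x_0\in S_j$. There are $C,c,r_0>0$ such that (1.1) holds for $x,y\in S_j\cap B_{r_0}(x_0)$ and $r<r_0$, with $\omega$ replaced by
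$$\omega_j(r)=\begin{cases}r^{c},&j=1,\\ \exp\big(-c\sqrt{|\log r|}\big),&j=2,\\ |\log r|^{-2/(j-2)},&j\ge3.\end{cases}$$
Moreover, $S_j\cap B_{r_0}(x_0)$ lies in a $(d-j)$-dimensional submanifold of class $C^{1,\omega_j}$.

**Theorem 3.** Let $2\le j<\min\{d,k\}$. There is a local minimizer with $0\in S_j$ such that, for some $C,c>0$ and all small $r$,
$$\|U_{0,r}-A_0\|_{L^2(\partial B_1)}\ge\begin{cases}\exp\big(-C\sqrt{|\log r|}\big),&j=2,\\ c\,|\log r|^{-2/(j-2)},&j\ge3.\end{cases}$$

**Corollary 4.** Let $u\ge0$ solve $\Delta u=1_{\{u>0\}}$. Let $x$ be a singular point whose blow-up $p$ has Hessian of rank $j\le d-1$. Then, for small $r$,
$$\|r^{-2}u(x+r\,\cdot)-p\|_{L^2(\partial B_1)}\le C\omega_j(r).$$
For $j\ge2$ this rate is sharp in the sense of Theorem 3.

For the obstacle problem, Colombo, Spolaor and Velichkov [CSV] proved the rate $|\log r|^{-2/(d-1)}$. Figalli and Serra [FS] proved a Hölder rate for $j=1$ and showed that Hölder rates fail in general. Corollary 4 improves the rate of [CSV] for every $2\le j\le d-1$.

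We do not determine the best constant $c$ in $\omega_1$ or $\omega_2$. Sharpness refers to the convergence rate, not to the regularity of the manifolds.

**Method.** We prove Łojasiewicz-type inequalities for the Weiss energy; deducing convergence from such inequalities goes back to Simon [Si]. The main new estimate, Proposition 5.1, is a Caccioppoli inequality in which the volume of $\{U=0\}$ cancels against part of the Dirichlet energy. Theorem 3 rests on the observation that gradients of solutions of the obstacle problem minimize $J$.

## 2. Preliminaries

Adding or deleting identically zero components preserves minimality, so in Sections 2–6 we assume $k\ge d$. We write $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ for the singular values of a $k\times d$ matrix. After orthogonal changes of coordinates in the domain and target, $A$ is *diagonal*:
$$Ax=(\sigma_1x_1,\dots,\sigma_dx_d,0,\dots,0).$$

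Suppose $0\in\Sigma$, write $U_r=U_{0,r}$, and set
$$Q(V)=\int_{B_1}|\nabla V|^2-\int_{\partial B_1}|V|^2,\qquad m(r)=|\{U_r=0\}\cap B_1|,\qquad E(r)=Q(U_r)-m(r).$$
Thus $E$ is the Weiss energy minus $|B_1|$. We use four known facts.

**(F1)** [MTV2] $U$ is locally Lipschitz and is harmonic in $\Omega_U$. Every sequence $r\to0$ has a subsequence along which $U_r$ converges, locally uniformly and in $H^1_{\rm loc}$, to a linear map. Hence $E(0+)=0$.

**(F2)** (Weiss formula [MTV1, MTV2]) $E$ is nondecreasing, and $rE'(r)\ge\int_{\partial B_1}|r\partial_rU_r|^2$ for a.e. $r$.

**(F3)** [SV2] Every blow-up $A_0$ at a point of $\Sigma$ satisfies $\sum_i\sigma_i(A_0)\ge1$.

**(F4)** [ACF] Let $u_\pm\ge0$ be continuous and subharmonic, with $u_+u_-=0$ and $u_\pm(0)=0$. Then $\prod_\pm r^{-2}\int_{B_r}|\nabla u_\pm|^2|x|^{2-d}$ is nondecreasing in $r$. As in [DESV], we apply this to $u_\pm=(e\cdot U)_\pm$, $e\in\mathbb R^k$.

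For a minimizer $V$ we write $K=\{V=0\}$, so $\nabla V=0$ a.e. on $K$. Minimality says that
$$\int_O(|\nabla V|^2-1_K)\le\int_O(|\nabla\tilde V|^2-1_{\{\tilde V=0\}})\quad\text{if }\tilde V-V\in H^1_0(O).\tag{2.1}$$
The inequality is unchanged if the same constant matrix is subtracted from both gradients. If $h$ is the harmonic replacement of $V$ in a ball $B$, then (2.1) gives
$$\int_B|\nabla(V-h)|^2\le|K\cap B|.\tag{2.2}$$

Subtracting a linear map does not change $Q$. So for $V=U_r$ and $W=V-Ax$, with $A$ any matrix,
$$E(\rho r)\le\rho^{-d}\int_{B_\rho}(|\nabla W|^2-1_K).\tag{2.3}$$

Finally, for $Z\in H^1(\mathbb R^n;\mathbb R^n)$ let $\operatorname{curl}Z=(\partial_aZ_b-\partial_bZ_a)_{a<b}$. With the unitary Fourier transform,
$$|\xi|^2|\hat Z|^2=|\widehat{\operatorname{div}Z}|^2+|\widehat{\operatorname{curl}Z}|^2,\qquad\int|\nabla Z|^2=\int(\operatorname{div}Z)^2+|\operatorname{curl}Z|^2.\tag{2.4}$$

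## 3. What the drop of the Weiss energy controls

Assume $0\in\Sigma$, $\overline B_2\subset D$, and $|\nabla U|\le L$ in $B_2$. In this section and the next, constants depend only on $d,k,L$. For $n\ge0$ put
$$r_n=2^{-n},\qquad b_n=E(2r_n)-E(r_n),$$
$$s_n=2^{-n/2}+\sum_{l\ge0}2^{-|n-l|/2}b_l,\qquad T_n=\sum_{l\ge n}s_l.$$
Then $0\le b_n\le s_n$, $s_l\le2^{|l-n|/2}s_n$ and $T_0\le C$. Exchanging the order of summation gives $T_n\le Cs_n+C\sum_{l\ge n}b_l$. Hence
$$T_n\le C\big(s_n+E(r_n/8)\big).\tag{3.1}$$

By (F2) and Cauchy–Schwarz,
$$\int_{r_l}^{2r_l}\|\partial_rU_r\|_{L^2(\partial B_1)}\,dr\le s_l^{1/2}.\tag{3.2}$$
Summing over dyadic intervals, we get
$$\|U_{tr_n}-U_{r_n}\|_{L^2(\partial B_1)}\le Ct^{-1/4}s_n^{1/2}\qquad(0<t\le1).\tag{3.3}$$

Let $M(r)$ be the mean of $\nabla U$ over $B_r$. By the divergence theorem, $M(r)x$ is the $L^2(\partial B_1)$ projection of $U_r$ onto the linear maps. Define
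$$X(r)=\int_{B_1}|\nabla U_r-M(r)|^2+m(r),\qquad\mathcal D(V)=\inf_{\Delta h=0\text{ in }B_{1/8}}\|V-h\|_{L^2(B_{1/8})}.$$

**Lemma 3.1.** Let $A_0$ be any blow-up at $0$. For all $n\ge0$:

(a) $X(r)\le Cs_n^{1/2}$ for $r_{n+1}\le r\le r_n$.

(b) $\sigma_i(M(r_n))^2\ge\sigma_i(A_0)^2-Cs_n^{1/2}$ for every $i$.

(c) $\|U_{r_n}-M(r_n)x\|_{L^2(B_1)}\le C\big(\mathcal D(U_{r_n})+s_n^{1/2}\big)$.

*Proof.* (a) Testing the equation in $\Omega_U$ with cutoffs times $U$ gives $Q(U_r)=\int_{\partial B_1}U_r\cdot r\partial_rU_r$ for a.e. $r$. Using $E\ge0$ and (3.2), we obtain
$$m(r)\le Q(U_r),\qquad\int_{r_l}^{2r_l}Q(U_r)\,\frac{dr}r\le Cs_l^{1/2}.\tag{3.4}$$

Let $h=\sum_{i\geq0}h_i$ be the harmonic replacement of $U_r$ in $B_1$, expanded in homogeneous harmonic polynomials. Then $h_1=M(r)x$, and $h_0=c(r)$ is the mean of $U_r$ on $\partial B_1$. With norms taken in $L^2(\partial B_1)$,
$$Q(U_r)=\int_{B_1}|\nabla(U_r-h)|^2+\sum_{i\ge0}(i-1)\|h_i\|^2,$$
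$$\int_{B_1}|\nabla U_r-M(r)|^2=\int_{B_1}|\nabla(U_r-h)|^2+\sum_{i\ge2}i\|h_i\|^2.$$
Therefore $X(r)\le3Q(U_r)+C|c(r)|^2$.

The means of $U_r$ and $h$ on $\partial B_{1/2}$ are $c(r/2)/2$ and $c(r)$. By (2.2) and the trace inequality,
$$|c(r)|\le\tfrac12|c(r/2)|+Cm(r)^{1/2}.$$
Since $|c|\le L$, iteration gives $|c(r)|^2\le C\sum_{l\ge0}2^{-l}m(2^{-l}r)$. Thus
$$X(r)\le C\sum_{l\ge0}2^{-l}Q(U_{2^{-l}r}).$$
Also $X(\rho)\le(r/\rho)^dX(r)$ for $\rho\le r$. Averaging over $r\in[r_n,2r_n]$ and using (3.4) proves (a).

(b) Fix a unit vector $e\in\mathbb R^k$. The probability measure on $B_r$ proportional to $|x|^{2-d}dx$ is the average of the uniform probability measures on the balls $B_{tr}$, $0<t\le1$, with respect to $\pi=\frac2d(\delta_1+(d-2)t\,dt)$. By (F4), (F1) and the arithmetic–geometric mean inequality,
$$|A_0^Te|^2\le\int\frac1{|B_{tr_n}|}\int_{B_{tr_n}}|\nabla(e\cdot U)|^2\,d\pi(t)\le\int\big(|M(tr_n)^Te|^2+CX(tr_n)\big)\,d\pi(t).$$
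By (a) and (3.3), the last integrand is at most $|M(r_n)^Te|^2+Ct^{-1/4}s_n^{1/2}$. Hence
$$A_0A_0^T\le M(r_n)M(r_n)^T+Cs_n^{1/2}I,$$
and the min–max principle gives (b).

(c) Let $W=U_{r_n}-M(r_n)x$, and let $W^*$ be the one-homogeneous extension of $W|_{\partial B_1}$. By (3.3), $\|W-W^*\|_{L^2(B_1)}\le Cs_n^{1/2}$.

The trace of $W^*$ contains no spherical harmonics of degree one. For $i\ne1$, the sine of the angle between $t$ and $t^i$ in $L^2((0,\frac18),t^{d-1}dt)$ is $\frac{|i-1|}{d+i+1}\ge\frac1{d+3}$. Expanding in spherical harmonics therefore gives
$$\|W^*\|_{L^2(B_{1/8})}\le(d+3)\mathcal D(W^*).$$
Since $W^*$ is homogeneous and $\mathcal D(W)=\mathcal D(U_{r_n})$, (c) follows. ∎

Define the increasing functions
$$\varphi_1(s)=s,\qquad\varphi_2(s)=s\log(e+1/s),\qquad\varphi_j(s)=s^{\frac12+\frac1j}\quad(j\ge3),$$
with $\varphi_j(0)=0$.

**Lemma 3.2.** Suppose that $T_n\le C_0\varphi(s_n)$ for $n\ge n_0$. In each of the following cases the blow-up $A_0$ is unique, and $\|U_r-A_0\|_{L^2(\partial B_1)}$ has the stated bound for $r\le1/2$:

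1. if $\varphi=\varphi_1$, the bound is $Cr^c$;
2. if $\varphi=\varphi_2$ and $T_{n_0}\le1/2$, it is $Ce^{-c\sqrt{|\log r|}}$;
3. if $\varphi(s)=s^\mu$ with $\frac12<\mu<1$, it is $C|\log r|^{-\frac{2\mu-1}{2-2\mu}}$, and moreover $T_n\le Cn^{-\mu/(1-\mu)}$.

Here the constants also depend on $C_0,n_0,\mu$.

*Proof.* By (3.2), it suffices to bound $\sum_{l\ge n}s_l^{1/2}$. Recall that $s_n=T_n-T_{n+1}\le T_n$.

In case 1, $T_{n+1}\le(1-c)T_n$, which gives the claim.

In case 2, put $y_n=\log(1/T_n)$. Since $T_n\le Cs_n^{1/2}$, we have $\log(e+1/s_n)\le Cy_n$. Thus $y_{n+1}-y_n\ge s_n/T_n\ge c/y_n$. So $y_{n+1}^2\ge y_n^2+2c$ and $T_n\le Ce^{-c\sqrt n}$. The claim follows after decreasing $c$.

In case 3, convexity gives
$$T_{n+1}^{1-1/\mu}-T_n^{1-1/\mu}\ge(\tfrac1\mu-1)T_n^{-1/\mu}s_n\ge c.$$
This proves the bound on $T_n$. Now sum the inequality $\sum_{l=N}^{2N-1}s_l^{1/2}\le(NT_N)^{1/2}$ over $N=n,2n,4n,\dots$ ∎

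## 4. Proof of Theorem 1

Let $V=U_{r_n}$, $A=M(r_n)$ and $W=V-Ax$, with $A$ diagonal. By Lemma 3.1(a), (b) and (F3), for $\delta=Cs_n^{1/4}$ we have
$$\int_{B_1}|\nabla W|^2+|K\cap B_1|\le\delta^2,\qquad\sum_i\sigma_i(A)\ge1-\delta.$$
Put $\tau=\delta^{2/(d+2)}$. We claim that
$$\mathcal D(V)^2\le C\tau\delta^2.\tag{4.1}$$

We may assume $\tau<1/4$. By Fubini's theorem there is $\rho\in[\frac12,1]$ with $|K\cap(B_\rho\setminus B_{\rho-\tau})|\le C\tau\delta^2$. Let $h$ be the harmonic replacement of $V$ in $B_\rho$. Since $\int_{B_\rho}|\nabla h-A|^2\le\delta^2$, interior estimates give
$$|\nabla h-A|\le C\delta\tau^{-d/2}=C\tau\quad\text{in }B_{\rho-\tau}.$$

Extend $Z=V-h$ by zero outside $B_\rho$. Apply div and curl to its first $d$ components, and set $f=1_K\operatorname{div}Z$. Almost everywhere on $K\cap B_{\rho-\tau}$ we have $\nabla Z=-\nabla h$, so $|f|\ge1-C\tau$ there. Consequently $\int f^2\ge|K\cap B_\rho|-C\tau\delta^2$. By (2.2) and (2.4),
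$$\int\Big((\operatorname{div}Z-f)^2+|\operatorname{curl}Z|^2+\sum_{i>d}|\nabla Z_i|^2\Big)=\int(|\nabla Z|^2-f^2)\le C\tau\delta^2.$$
Hence $|\xi||\hat Z|\le|\hat f|+g$ with $\|g\|_2^2\le C\tau\delta^2$. Also $\|f\|_2\le\delta$ and $\|f\|_1\le\delta^2$.

Since $Z$ is supported in $\overline B_1$, we have $\|\hat Z\|_\infty\le C\|Z\|_2$. So a fixed small ball $\{|\xi|<c\}$ carries at most half of $\int|\hat Z|^2$. Splitting the remaining frequencies at $|\xi|=1/\tau$ gives
$$\|Z\|_2^2\le C(\tau\delta^2+\delta^4\tau^{-d}+\tau^2\delta^2)\le C\tau\delta^2.$$
This proves (4.1). Lemma 3.1(c) now yields
$$\|W\|_{L^2(B_1)}\le C\delta^{1+\frac1{d+2}}.\tag{4.2}$$

Choose a new $\rho\in[\frac12,1]$ for which the $L^2(\partial B_\rho)$ norms of $W$ and $\nabla W$ are at most $C$ times their $L^2(B_1)$ norms. By expansion in spherical harmonics, the harmonic extension of $W|_{\partial B_\rho}$ has Dirichlet energy at most $\|W\|_{L^2(\partial B_\rho)}\|\nabla W\|_{L^2(\partial B_\rho)}$. Then (2.1) and (2.3) give $E(r_n/2)\le C\delta^{2+1/(d+2)}$. By (3.1),
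$$T_n\le Cs_n^\mu,\qquad\mu=\frac12+\frac1{4(d+2)}.$$
Lemma 3.2 gives uniqueness, with rate $|\log r|^{-1/(2d+3)}$. The constants depend only on $d,k,L$. After translation and a fixed rescaling, the estimate therefore holds uniformly on $\Sigma\cap F$.

Integrating in the radius gives the same rate in $L^2(B_1)$. By the Lipschitz bound, $U_{x,r}\to A_x$ uniformly on $B_1$, so $U$ is differentiable at $x$.

Now let $x,y\in\Sigma\cap F$ be close, and put $r=2|x-y|$. On $B_{r/2}(x)$, both $A_x(\cdot-x)$ and $A_y(\cdot-y)$ approximate $U$ with root mean square error at most $Cr\omega(r)$. Their difference is affine, so
$$|A_x-A_y|\le C\omega(|x-y|),\qquad|A_y(x-y)|\le C|x-y|\,\omega(|x-y|).\tag{4.3}$$
These are Whitney's conditions for the jet $(0,A_x)$. Hence there is $G\in C^{1,\omega}(\mathbb R^d;\mathbb R^k)$ with $G(x)=0$ and $\nabla G(x)=A_x$ on $\Sigma\cap F$.

If $x_0\in S_j$, take $F$ to be a neighborhood of $x_0$ and compose $G$ with the projection onto the image of $A_{x_0}$. By the implicit function theorem, the zero set of this map near $x_0$ is a $C^{1,\omega}$ manifold of dimension $d-j$. It contains $\Sigma$ near $x_0$. ∎

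## 5. Sharp estimates near a linear map

Fix $1\le j\le d-1$ and $L,\kappa>0$. Let $V$ be a local minimizer in a neighborhood of $\overline B_1$, with $V(0)=0$ and $|\nabla V|\le L$. Let $A$ satisfy
$$|A|\le L,\qquad\sigma_j(A)\ge\kappa,\qquad\sigma_1(A)+\dots+\sigma_j(A)\ge1.\tag{5.1}$$
The rank of $A$ may exceed $j$. Put
$$W=V-Ax,\qquad\varepsilon=\|W\|_{L^2(B_1)},\qquad m=|K\cap B_1|.$$
Constants now depend on $d,k,L,\kappa$.

**Proposition 5.1.**

(i) If $\varepsilon$ is small enough, there is $\rho\in[\frac18,\frac14]$ with $\int_{B_\rho}(|\nabla W|^2-1_K)\le C\varepsilon^2$.

(ii) For every $\theta>0$ there is $\varepsilon_\theta>0$ such that, if $\varepsilon\le\varepsilon_\theta$ and $\varphi_j(m^2)\le\varepsilon_\theta\varepsilon^2$, then $\mathcal D(V)\le\theta\varepsilon$.

We may assume that $\varepsilon>0$ and that $A$ is diagonal. Split
$$x=(x',x'')\in\mathbb R^j\times\mathbb R^{d-j},\qquad V=(V',V'')\in\mathbb R^j\times\mathbb R^{k-j},$$
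so that $Ax=(A'x',A''x'')$ and $\operatorname{tr}A'\ge1$. Primes on differential operators indicate the variables. Write $\mathcal C_\rho=B'_\rho\times B''_\rho$.

Since $W$ is uniformly Lipschitz, $\|W\|_{L^\infty(B_1)}\le C\varepsilon^{2/(d+2)}$. Also $\kappa|x'|\le|V|+|W|$. So for small $\varepsilon$,
$$K\cap B_1\subset\{|x'|\le C\varepsilon^{2/(d+2)}\}\subset\{|x'|<1/16\}.\tag{5.2}$$

Arguing by contradiction, (ii) follows from this statement:

> $(*)$ Along any sequence of pairs $(V,A)$ with $\varepsilon\to0$ and $\varphi_j(m^2)/\varepsilon^2\to0$, a subsequence of $W/\varepsilon$ converges in $L^2(B_{1/8})$ to a harmonic map.

We omit the sequence index when proving $(*)$.

### 5.1. The case $j\ge2$

**Step 1: a weighted estimate.** Let $g=\eta|V|$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $\mathcal C_{1/2}$. The map $W$ is harmonic in $\Omega_V$, and $g^2W\in H^1_0(\Omega_V\cap B_1)$. Testing with $g^2W$ gives
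$$\int g^2|\nabla W|^2\le4\int|W|^2|\nabla g|^2\le C\varepsilon^2.$$
Using $\kappa|x'|\le|V|+|W|$ and $|\nabla W|\le2L$, we obtain
$$\int_{\mathcal C_{1/2}}|x'|^2(|\nabla W|^2+1_K)\le C\varepsilon^2.\tag{5.3}$$

Choose $\zeta\in C_c^\infty(B'_{1/2})$ equal to $1$ on $B'_{1/4}$. On $\mathcal C_{1/2}$ write $W=Z+Y$ with $Z=\zeta(x')W$. Extend $Z$ and $1_{K\cap\mathcal C_{1/2}}$ by zero to $\mathbb R^j\times B''_{1/2}$, and keep writing $1_K$ for the latter. Set $R=|Z|+|x'||\nabla Z|$. By (5.3),
$$\int R^2+\int_{\mathcal C_{1/2}}|\nabla Y|^2\le C\varepsilon^2.$$

Almost everywhere on $K$ we have $\operatorname{div}'Z'=-\operatorname{tr}A'\le-1$. Applying (2.4) on slices gives, for a.e. $x''$,
$$P(x''):=\int_{\mathbb R^j}(|\nabla'Z'|^2-1_K)\,dx'\ge\int_{\mathbb R^j}\big(|\operatorname{curl}'Z'|^2+1_{K^c}(\operatorname{div}'Z')^2\big)dx'\ge0.\tag{5.4}$$

**Step 2: collapsing the zero set.** Let $\lambda(x'')=1-\chi(x'')^2$, where $\chi\in C_c^\infty(B''_{1/2})$, $0\le\chi\le1$, and $\chi=1$ on $B''_{1/4}$. Then $|\nabla\lambda|^2\le C(1-\lambda)$. Define
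$$\tilde Z(x',x'')=\big(\lambda Z'(x'/\lambda,x''),\ Z''(x'/\lambda,x'')\big)$$
where $\lambda>0$, and $\tilde Z=0$ where $\lambda=0$.

Change variables by $x'=\lambda y'$. Using $\lambda^{j/2}\le\lambda$ and Young's inequality in the second line below, we find
$$\int|\nabla'\tilde Z|^2=\int_{\{\lambda>0\}}\big(\lambda^j|\nabla'Z'|^2+\lambda^{j-2}|\nabla'Z''|^2\big),\tag{5.5}$$
$$\int|\nabla''\tilde Z|^2\le\int\big(\lambda|\nabla''Z|+C|\nabla\lambda|R\big)^2\le\int\frac{1+\lambda^2}2|\nabla''Z|^2+C\varepsilon^2.\tag{5.6}$$
To see that $\tilde Z\in H^1$, replace $\lambda$ by $\max\{\lambda,t\}$. The resulting Lipschitz maps are bounded in $H^1$ by the same computation, and they converge to $\tilde Z$ in $L^2$ as $t\to0$.

The competitor $\tilde V=Ax+Y+\tilde Z$ equals $V$ on $\partial\mathcal C_{1/2}$. If $(y',x'')\in K$ and $\lambda(x'')>0$, then by (5.2)
$$\tilde V(\lambda y',x'')=\big(\lambda V'(y',x''),V''(y',x'')\big)=0.$$
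So $|\{\tilde V=0\}|\ge\int\lambda^j1_K$.

The cross terms $\int\nabla Y:\nabla Z$ and $\int\nabla Y:\nabla\tilde Z$ are $O(\varepsilon^2)$. Indeed, $Y$ vanishes for $|x'|\le1/4$. In the region $|x'|\ge1/4$, the map $\tilde Z$ vanishes unless $\lambda\ge1/2$, so (5.3) bounds the energies of both $Z$ and $\tilde Z$ there by $C\varepsilon^2$.

Thus (2.1) gives
$$\int(|\nabla Z|^2-1_K)\le\int|\nabla\tilde Z|^2-\int\lambda^j1_K+C\varepsilon^2.$$
Inserting (5.5) and (5.6), we get
$$\int(1-\lambda^j)P\,dx''+\int_{\{\lambda=0\}}|\nabla'Z''|^2+\frac12\int(1-\lambda^2)|\nabla''Z|^2\le C\varepsilon^2.$$
Since $P\ge0$, it follows that
$$\int_{B''_{1/4}}P\,dx''+\int_{\mathbb R^j\times B''_{1/4}}\big(|\nabla'Z''|^2+|\nabla''Z|^2\big)\le C\varepsilon^2.\tag{5.7}$$

**Step 3: proof of (i).** Let $\psi\in C_c^\infty(B_{1/4})$ be radially nonincreasing and equal to $1$ on $B_{1/8}$. Then $|\psi(x)-\psi(0,x'')|\le C|x'|^2$, and $Z=W$ on the support of $\psi$. By (5.3), (5.4) and (5.7),
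$$\int\psi\,(|\nabla W|^2-1_K)\le\int\psi(0,x'')(|\nabla Z|^2-1_K)+C\varepsilon^2\le C\varepsilon^2.$$
The left side is an average of $\int_{B_\rho}(|\nabla W|^2-1_K)$ over $\rho\in[\frac18,\frac14]$. This proves (i).

**Step 4: proof of $(*)$.** Choose $\eta\in C_c^\infty(B''_{1/4})$ equal to $1$ on $B''_{1/8}$. Put
$$z=\eta(x'')Z/\varepsilon,\qquad f=1_K\operatorname{div}'z'.$$
Then $\|f\|_1\le Cm/\varepsilon$ and $\|f\|_2^2\le Cm/\varepsilon^2$. By (5.4) and (5.7), the quantities $z$, $\nabla''z$, $\nabla'z''$, $\operatorname{curl}'z'$ and $\operatorname{div}'z'-f$ are bounded in $L^2(\mathbb R^d)$. Hence
$$(1+|\xi|)|\hat z|\le|\hat f|+g,\qquad\|g\|_2+\big\||\xi''|\hat z\big\|_2\le C.\tag{5.8}$$

Fix $N\ge1$. If $m=0$ then $f=0$. Otherwise, splitting at $|\xi'|=m^{-1/j}$ gives
$$\begin{aligned}\int_{|\xi''|\le N}\frac{|\hat f|^2}{(1+|\xi|)^2}&\le\frac{C_N}{\varepsilon^2}\Big(m^2\int_{|\xi'|\le m^{-1/j}}\frac{d\xi'}{(1+|\xi'|)^2}+m^{1+2/j}\Big)\\&\le C_N\frac{\varphi_j(m^2)}{\varepsilon^2}\longrightarrow0.\end{aligned}\tag{5.9}$$
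Treating $|\xi''|>N$ and $|\xi''|\le N$ separately, (5.8) and (5.9) give
$$\limsup\int_{|\xi|\ge N}|\hat z|^2\le CN^{-2}.$$

The maps $z$ are supported in a fixed compact set, so a subsequence converges in $L^2$ to some $z_\infty$. By (5.8) and (5.9), $\int_{|\xi|\le N}(1+|\xi|)^2|\hat z_\infty|^2\le C$ for every $N$. Thus $z_\infty\in H^1$.

By (5.2), $z_\infty$ is harmonic in $B_{1/8}\setminus\{x'=0\}$. A subspace of codimension at least two has zero capacity, so $z_\infty$ is harmonic in $B_{1/8}$. Since $z=W/\varepsilon$ there, $(*)$ follows.

### 5.2. The case $j=1$

Write $v=V'$, $\sigma=\sigma_1(A)\ge1$ and $w=W'=v-\sigma x_1$.

For $\frac18\le\rho<\rho'\le\frac23$, choose a smooth function $\gamma_{\rho,\rho'}=1-\gamma_1(x_1)\gamma_2(x'')$ with values in $[0,1]$ that vanishes on $\mathcal C_\rho$, equals $1$ on $\partial\mathcal C_{\rho'}$, and satisfies $|\Delta\gamma_{\rho,\rho'}|\le C(\rho'-\rho)^{-2}$. By (5.2), $\partial_1\gamma_{\rho,\rho'}=0$ on $K$.

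**Step 1: a comparison inequality.** Let $g_-\le g_+$ be smooth on $\overline{\mathcal C_{\rho'}}$, with $g_-\le v\le g_+$ on the boundary and $\partial_1g_\pm>0$ on $K$. Put
$$\phi_+=(v-g_+)_+,\qquad\phi_-=(g_--v)_+.$$
Let $O\subset\{g_+=g_-\}$ be open, possibly empty, and let $\tilde V''-V''\in H^1_0(O)$.

The competitor $(v-\phi_++\phi_-,\tilde V'')$ vanishes a.e. on $K\cap\{\phi_+=\phi_-=0\}$. Indeed, outside $O$ it equals $V$ on this set, and the part of this set inside $O$ lies in the null set $K\cap\{g_+=0\}$. Using (2.1) and integrating by parts, we obtain
$$\sum_\pm\int_{\{\phi_\pm>0\}}(|\nabla\phi_\pm|^2-1_K)+\int_O(|\nabla V''|^2-|\nabla\tilde V''|^2)\le2\sum_\pm\int\phi_\pm|\Delta g_\pm|.\tag{5.10}$$
Note that $\nabla\phi_\pm=\mp\nabla g_\pm$ a.e. on $K\cap\{\phi_\pm>0\}$.

**Step 2: $|w|\le C_1\varepsilon$ in $\mathcal C_{1/2}$.** Let $N(\rho)=\sup_{\mathcal C_\rho}w_+$. Fix $\frac12\le\rho<\rho'\le\frac23$, and put $\tau=\rho'-\rho$ and $N=N(\rho')$. For $t\ge0$, apply (5.10) with $O=\emptyset$ and
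$$g_+=\sigma x_1+N\gamma_{\rho,\rho'}+t,\qquad g_-=\sigma x_1-\|w\|_{L^\infty(B_1)}.$$
Then $\phi_-=0$, and $\phi=\phi_+$ satisfies $\partial_1\phi=-\sigma\le-1$ a.e. on $K\cap\{\phi>0\}$. With $y(t)=\int\phi$, we get
$$\int\big(|\nabla''\phi|^2+(\partial_1\phi)_+^2\big)\le CN\tau^{-2}y.$$

Since $\phi$ vanishes on the boundary, $\int|\partial_1\phi|=2\int(\partial_1\phi)_+$. Also $|\{\phi>0\}|=-y'(t)$ for a.e. $t$. The Sobolev inequality in $W^{1,1}_0$ therefore gives
$$y\le C(-y')^{1/d}\|\nabla\phi\|_1\le C(-y')^{\frac1d+\frac12}(N\tau^{-2}y)^{1/2}.$$
So, as long as $y>0$,
$$-\big(y^{2/(d+2)}\big)'\ge c(\tau^2/N)^{d/(d+2)}.$$
We have $y(0)\le C\varepsilon$, and $y(t)=0$ implies $N(\rho)\le t$. Hence
$$N(\rho)\le CN(\rho')^{\frac d{d+2}}(\tau^{-d}\varepsilon)^{\frac2{d+2}}\le\tfrac12N(\rho')+C(\rho'-\rho)^{-d}\varepsilon.$$
The standard iteration over radii gives $N(1/2)\le C_1\varepsilon$. Applying this to $-V(-x)$ bounds $w_-$.

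**Step 3: proof of (i).** Let $\eta\in C_c^\infty(\mathcal C_{1/3})$, with $0\le\eta\le1$ and $\eta=1$ on $\mathcal C_{1/4}$. Apply (5.10) with
$$g_\pm=\sigma x_1\pm C_1\varepsilon\gamma_{1/3,1/2},\qquad O=\mathcal C_{1/3},\qquad\tilde V''=V''-\eta^2W''.$$
The right side of (5.10) is at most $C\varepsilon^2$. The integrands in the first sum are nonnegative, and $\phi_\pm=w_\pm$ on $O$. By convexity,
$$|\nabla((1-\eta^2)W'')|^2\le(1-\eta^2)|\nabla W''|^2+4|\nabla\eta|^2|W''|^2,$$
so the integral over $O$ is at least $\int\eta^2|\nabla W''|^2-C\varepsilon^2$. We conclude that
$$\int_{\mathcal C_{1/4}}(|\nabla w|^2-1_K)+\int_{\mathcal C_{1/4}}|\nabla W''|^2\le C\varepsilon^2.\tag{5.11}$$
Both integrands are nonnegative a.e., so (i) holds with $\rho=1/4$.

**Step 4: proof of $(*)$.** Now $m=o(\varepsilon)$. By Step 2 and (5.11), on $\mathcal C_{1/4}$ the functions $w/\varepsilon$ are bounded in $L^\infty\cap W^{1,1}$, and the maps $W''/\varepsilon$ are bounded in $H^1$. So a subsequence of $W/\varepsilon$ converges in $L^2(\mathcal C_{1/4})$ to some $(z_1,z'')$.

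Stationarity of $V$ under the inner variation $\psi e_1$, with $\psi\in C_c^\infty(\mathcal C_{1/4})$, reads
$$\int(|\nabla V|^2-1_K)\,\partial_1\psi-2\sum_a\int(\partial_1V\cdot\partial_aV)\,\partial_a\psi=0.$$
Substitute $\nabla V=A+\nabla W$. The constant terms integrate to zero, and so do the terms $Ae_a\cdot(\partial_aW\,\partial_1\psi-\partial_1W\,\partial_a\psi)$. What remains gives
$$2\sigma\Big|\int\nabla w\cdot\nabla\psi\Big|\le C_\psi\int_{\mathcal C_{1/4}}(|\nabla W|^2+1_K)\le C_\psi(\varepsilon^2+m)=o(\varepsilon).$$
Thus $z_1$ is harmonic in $\mathcal C_{1/4}$.

Finally, apply (5.10) with
$$g_\pm=\sigma x_1+\varepsilon z_1\pm2C_1\varepsilon\gamma_{1/6,1/5},\qquad O=B_{1/8},$$
and with $\tilde V''$ the harmonic replacement of $V''$ in $O$. We have $|\nabla g_\pm|^2\ge1-C\varepsilon$, $|\Delta g_\pm|\le C\varepsilon$ and $\phi_\pm\le|w-\varepsilon z_1|$. Hence
$$\int_{B_{1/8}}|\nabla(V''-\tilde V'')|^2\le C\varepsilon m+C\varepsilon\|w-\varepsilon z_1\|_{L^1(\mathcal C_{1/4})}=o(\varepsilon^2).$$
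So $z''$ is the $L^2(B_{1/8})$ limit of the harmonic maps $(\tilde V''-A''x'')/\varepsilon$. This proves $(*)$ and completes the proof of Proposition 5.1. ∎

## 6. Proof of Theorem 2

By Theorem 1 there is $\kappa>0$ such that $\sigma_j(A_x)\ge2\kappa$ for all $x\in S_j$ near $x_0$. Translate such a point to $0$ and rescale by a fixed factor, so that Section 3 applies. By Section 4, $T_n\to0$ uniformly in the chosen point. All the choices below are therefore uniform.

For large $n$ and $i\le j$, Lemma 3.1(b) gives
$$\sigma_i(M(r_n))\ge\sigma_i(A_0)-Cs_n^{1/2}\ge\kappa.$$
Since $A_0$ has rank $j$, (F3) gives $\sum_{i\le j}\sigma_i(M(r_n))\ge1-Cs_n^{1/2}$. Increase the largest singular value of $M(r_n)$ by $Cs_n^{1/2}$. The resulting matrix $A$ satisfies (5.1), with $L+1$ in place of $L$.

Let $V=U_{r_n}$ and $\varepsilon=\|V-Ax\|_{L^2(B_1)}$. By (4.2), $\varepsilon$ is small for large $n$. By Lemma 3.1(a) and (c),
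$$m(r_n)^2\le Cs_n,\qquad\varepsilon\le C_2\big(\mathcal D(V)+s_n^{1/2}\big).$$
Apply Proposition 5.1(ii) with $\theta=1/(2C_2)$. Either $\varepsilon^2\le C\varphi_j(m(r_n)^2)$, or $\varepsilon\le2C_2s_n^{1/2}$. In both cases $\varepsilon^2\le C\varphi_j(s_n)$.

Proposition 5.1(i) and (2.3) now give $E(r_n/8)\le C\varphi_j(s_n)$. By (3.1),
$$T_n\le C\varphi_j(s_n)$$
for all large $n$. Lemma 3.2 gives the rate $\omega_j$. For $j\ge3$, note that $\mu=\frac12+\frac1j$ yields $\frac{2\mu-1}{2-2\mu}=\frac2{j-2}$.

The proof of (4.3) and the Whitney argument now apply to $S_j$ near $x_0$, with modulus $\omega_j$. ∎

## 7. The obstacle problem and sharpness

A link between linear minimizers and the ellipsoidal global solutions of the obstacle problem appears in [SV2]. The next proposition applies to every solution.

**Proposition 7.1.** If $u\in C^{1,1}_{\rm loc}(D)$ satisfies $\Delta u=1_{\{\nabla u\ne0\}}$ a.e., then $U=\nabla u$ is a local minimizer of $J$.

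*Proof.* Let $V=U+Z$ with $Z\in H^1_0(O;\mathbb R^d)$ and $O\Subset D$. Integration by parts gives $\int\nabla U:\nabla Z=\int\operatorname{div}U\operatorname{div}Z$. So by (2.4),
$$\int_O(|\nabla V|^2-|\nabla U|^2)\ge\int_O\big((\operatorname{div}V)^2-(\operatorname{div}U)^2\big).$$
Almost everywhere,
$$(\operatorname{div}V)^2+1_{\{V\ne0\}}\ge2\operatorname{div}V,$$
with equality when $V=U$. Since $\int_O\operatorname{div}V=\int_O\operatorname{div}U$, the claim follows. ∎

Solutions of the obstacle problem satisfy the hypothesis. Indeed, they are locally $C^{1,1}$, their gradient vanishes on $\{u=0\}$, and $\Delta u=0$ a.e. on $\{\nabla u=0\}$. A singular point whose blow-up $p$ has Hessian of rank $j$ belongs to $S_j$ for $U=\nabla u$.

Put $w_r=r^{-2}u(x+r\,\cdot)-p$. For $y\in\partial B_1$ we have $w_r(y)=\int_0^1t\,y\cdot\nabla w_{tr}(y)\,dt$. Theorem 2 therefore gives the upper bound in Corollary 4.

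### Proof of Theorem 3 and of sharpness in Corollary 4

It suffices to construct a solution of the obstacle problem in dimension $d=j+1$. We can then extend it constantly in further variables, take its gradient, and add or delete zero components.

Besides comparison, nondegeneracy and the regular/singular dichotomy [C], we use the following facts ([Mo] and [FS, Section 2]). Suppose $0$ is a singular point of $u$. Let $p\ge0$ be **any** homogeneous quadratic polynomial with $\Delta p=1$, and put $w=u-p$ and $w_r=r^{-2}w(r\,\cdot)$. Then:

- $H(r)=\|w_r\|_{L^2(\partial B_1)}$ is nondecreasing;
- where $H>0$, the frequency $\mathcal N(r)=H(r)^{-2}\int_{B_1}|\nabla w_r|^2$ is nondecreasing and at least $2$.

**Step 1: construction.** We tune a parameter in a symmetric family, following the idea of the anomalous example in [FS]. Let
$$p=\frac{|x'|^2}{2j},\qquad q=c_0\Big(\frac{|x'|^2}j-x_d^2\Big),$$
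where $c_0>0$ is chosen so that $\|q\|_{L^2(\partial B_1)}=1$. For small $\varepsilon>0$, let $u^t$ solve the obstacle problem in $B_1$ with boundary values $(p+\varepsilon q+t)_+$.

By comparison, $u^t$ is continuous and nondecreasing in $t$. Moreover $u^t\ge p+\varepsilon q+t$, and $u^t\le p$ for $t\le-C\varepsilon$. So there is a largest $t_*$ with $u^{t_*}(0)=0$, and $-C\varepsilon\le t_*\le0$. Put $u=u^{t_*}$.

The nondegeneracy bound $\sup_{B_r}u^t\ge r^2/(2d)$ holds for $t>t_*$ and passes to the limit. Hence $0$ is a free boundary point of $u$. It is singular because $u$ is invariant under $O(j)\times O(1)$, and in particular even.

Comparison gives $|w|\le C\varepsilon$, so $H\le C\varepsilon$. Also $w\Delta w=p\,1_{\{u=0\}}\ge0$, so $w^2$ is subharmonic. Writing $u_r=p+w_r$, we get for each $\rho<1$
$$\sup_{B_\rho}|w_r|\le C_\rho H(r),\qquad\{u_r=0\}\cap B_\rho\subset\{|x'|^2\le C_\rho H(r)\}.\tag{7.1}$$

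**Step 2: the term $q$ dominates at every scale.** Put $a(r)=\int_{\partial B_1}w_rq$. We claim that, if $\varepsilon$ is small enough,
$$a(r)\ge\tfrac12H(r)>0,\qquad H(r/2)\ge\tfrac12H(r)\qquad(0<r\le\tfrac12).\tag{7.2}$$

First let $\varepsilon\to0$, along a subsequence with $t_*/\varepsilon\to\bar t$. The functions $w/\varepsilon$ are bounded. Outside the tube $\{|x'|^2\le C\varepsilon\}$ they are harmonic, with boundary values $q+t_*/\varepsilon$. The axis has zero capacity, so $w/\varepsilon\to q+\bar t$ locally uniformly off the axis. Monotonicity of $H$ forces $\bar t=0$.

For $0\le\psi\in C_c^\infty(B_1)$, the inequality $w\Delta w\ge0$ gives
$$\varepsilon^{-2}\int\psi|\nabla w|^2\le\frac1{2\varepsilon^2}\int w^2\Delta\psi\longrightarrow\int\psi|\nabla q|^2.$$
Hence $\mathcal N(1/2)\to2$. Also $a(1/2)>0$ for small $\varepsilon$.

Next take any sequence $\varepsilon\to0$ and any radii $r\le1/2$ with $H(r)>0$. The functions $w_r/H(r)$ have unit norm on $\partial B_1$ and Dirichlet energy at most $2+o(1)$. A subsequence converges weakly in $H^1(B_1)$, and strongly in $L^2$ on each sphere about $0$, to some $w_\infty$.

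By (7.1), $w_\infty$ is harmonic off the axis, and hence in $B_1$. Monotonicity of $H$ gives $\|w_\infty(\rho\,\cdot)\|_{L^2(\partial B_1)}\le\rho^2$, so $w_\infty$ has no terms of degree less than two. The energy bound then forces it to be homogeneous of degree two. By symmetry, $w_\infty=\pm q$.

Thus, for small $\varepsilon$, we have $|a(r)|\ge H(r)/2$ and $H(r/2)\ge H(r)/2$ whenever $r\le1/2$ and $H(r)>0$. Starting from $r=1/2$, this shows that $H$ never vanishes. By continuity $a$ stays positive, which proves (7.2).

Fix such an $\varepsilon$. By symmetry, the blow-up of $u$ at $0$ is $p+a(0+)q$. It is nonnegative on the axis, so $a(0+)\le0$. By (7.2), $a(0+)=0$. The blow-up is therefore $p$, and $0\in S_j$ for $U=\nabla u$.

**Step 3: the lower bound.** Fix a small $r$ and write $H=H(r)$. By (7.1), for a suitable constant $C_3$ the function $f=w_r+2C_3H$ lies between $C_3H$ and $3C_3H$ in $B_{3/4}$. It satisfies $-\Delta f=1_{\{u_r=0\}}$. For Lipschitz $\psi$ compactly supported in $B_{3/4}$, testing with $\psi^2/f$ gives
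$$\int_{\{u_r=0\}}\psi^2\le CH\int|\nabla\psi|^2.$$

Take $\psi$ to be the usual capacitary cutoff of the tube $\{|x'|^2\le CH\}\cap B_{1/2}$. Its energy is at most $CH^{(j-2)/2}$ if $j\ge3$, and at most $C/|\log H|$ if $j=2$. Therefore
$$|\{u_r=0\}\cap B_{1/2}|\le\begin{cases}CH/|\log H|,&j=2,\\ CH^{j/2},&j\ge3.\end{cases}\tag{7.3}$$

By Green's formula,
$$ra'(r)=\int_{\partial B_1}(\partial_\nu w_r-2w_r)\,q=-\int_{\{u_r=0\}\cap B_1}q.$$
Apply (7.3) at radius $2r$, and use $a(r)\le H(2r)\le4a(r)$ from (7.2). For small $r$ we obtain
$$|ra'|\le\frac{Ca}{|\log a|}\quad(j=2),\qquad|ra'|\le Ca^{j/2}\quad(j\ge3).$$
So $(\log a)^2$ if $j=2$, and $a^{-(j-2)/2}$ if $j\ge3$, is a Lipschitz function of $\log r$. It follows that
$$a(r)\ge e^{-C\sqrt{|\log r|}}\quad(j=2),\qquad a(r)\ge c\,|\log r|^{-2/(j-2)}\quad(j\ge3).$$

Since $H\ge a$, this proves sharpness in Corollary 4. Finally, $U_{0,r}-A_0=\nabla w_r$ and $ra'=o(a)$, so for small $r$
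$$\|U_{0,r}-A_0\|_{L^2(\partial B_1)}\ge\int_{\partial B_1}q\,\partial_\nu w_r=2a+ra'\ge a.$$
This proves Theorem 3. ∎
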